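\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\rH}{\mathrm H}
\newcommand{\rW}{\mathrm W}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\str}{\operatorname{str}}
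\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ra}{\rightarrow}

\title[Derived equivalence and real points]{Derived equivalence and real points on algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the existence of a real point is a derived invariant of smooth
projective varieties over $\bR$, in every dimension. When the canonical bundle
is trivial, derived equivalences preserve the volume of the real locus.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Consider smooth projective, geometrically integral varieties $X$ and $Y$ over a
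field $K$, related by a $K$-linear exact equivalence
$$
\Phi: D^b(X)\ra D^b(Y).
$$
Esnault asked (see \cite[Question 2]{AB}) whether
$$
X(K)\neq\emptyset \quad\Leftrightarrow\quad Y(K)\neq\emptyset .
$$
The answer is affirmative for
\begin{itemize}
\item curves of genus one, over any field \cite{AKW},
\item varieties of dimension at most three over finite fields \cite{Hon15,Hon18},
\item K3 surfaces over $\bR$ \cite[Prop.~25]{HT17},
\item isotrivial K3 surfaces over $\bC((t))$ \cite{HT23}.
\end{itemize}
It is negative in general: Addington, Antieau, Frei, and Honigs \cite{AAFH}
found counterexamples over $\bQ$, $\bF_q(t)$, and $\bC(x,y)$. Their examples
over $\bQ$ have points in every completion, so they leave the question open
over local fields. The analogous statement for \emph{twisted} K3 surfaces
fails over $\bR$ \cite{ADPZ}.

We settle the archimedean case, with no restriction on the dimension or the
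geometry.

\begin{theo}\label{theo:main}
Let $X$ and $Y$ be smooth projective varieties over $\bR$ that are derived
equivalent over $\bR$. Then $X(\bR)\neq\emptyset$ if and only if
$Y(\bR)\neq\emptyset$.
\end{theo}

The same then holds over every real closed field, and for totally real points
of varieties over $\bQ$ (Corollary~\ref{coro:closed}). To our knowledge,
Theorem~\ref{theo:main} is new already for Calabi--Yau threefolds.

For K3 surfaces, Hassett and Tschinkel read off the topology of the real locus
from cohomology, using Nikulin's classification. In higher dimensions this
topology is not preserved: Example~\ref{exam:components} gives derived
equivalent threefolds whose real loci have three and two connected components.
The invariant we use is a volume. Recall that when the canonical bundles are
trivial, the map $\Phi^{\rH}$ induced by $\Phi$ on complex cohomology identifies
the lines $\rH^{n,0}(X)$ and $\rH^{n,0}(Y)$ of holomorphic volume forms.

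\begin{theo}\label{theo:volume}
Let $X$ and $Y$ be smooth projective varieties over $\bR$, of dimension
$n\ge 1$, with trivial canonical bundles, and let $\Phi$ be a derived
equivalence over $\bR$. Let $\Omega_X$ be a holomorphic volume form on $X(\bC)$
and $\Omega_Y=\Phi^{\rH}(\Omega_X)$. Then
$$
\int_{X(\bR)}|\Omega_X|=\int_{Y(\bR)}|\Omega_Y|.
$$
\end{theo}

The idea is as follows. For $x\in X(\bC)$, Serre duality and complex
conjugation put a Hermitian form on
$$
\mathrm{RHom}\big(\Phi(\cO_{\bar x}),\Phi(\cO_x)\big).
$$
We compute the signature of this family of forms, a cohomology class on
$X(\bC)$, in two ways. The complex is acyclic unless $x$ is real, and the
leading term of the signature is a multiple of the fundamental class of
$X(\bR)$. On the other hand, the family is a direct image along $Y$, so its
signature is an integral over $Y(\bR)$. Pairing with $\Omega_X$ gives
Theorem~\ref{theo:volume}.

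The second computation is in the spirit of the $G$-signature theorem
\cite{AS}; related index formulas describe the charges of orientifold planes
in physics \cite{BH}. We carry it out in Witt groups, using the comparison
theorem of Brumfiel \cite{Bru} and Karoubi--Schlichting--Weibel \cite{KSW}.
That $X(\bR)$ is calibrated by $\Omega_X$, and so is homologically nontrivial,
is familiar from special Lagrangian geometry \cite{Bry}.

Section~\ref{sect:gen} collects what we need on kernels, Witt groups, and
signatures. Theorem~\ref{theo:volume} is proved in Section~\ref{sect:volume}.
In Section~\ref{sect:support} we deduce Theorem~\ref{theo:main} by analyzing
the support of the kernel, and end with examples and questions.

\section{Generalities}
\label{sect:gen}

Varieties are geometrically integral, and functors between derived categories
are derived. A \emph{volume form} is a trivialization of the canonical bundle.

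\subsection{Fourier--Mukai kernels}
\label{subsect:FM}

Let $X$ and $Y$ be smooth projective varieties over $\bR$, and $p,q$ the
projections from $X\times Y$. Every equivalence $D^b(X)\ra D^b(Y)$ has the form
$$
\Phi_P=q_*(p^*(-)\otimes P),\qquad P\in D^b(X\times Y)
$$
\cite{Orl97}, and whether $\Phi_P$ is an equivalence may be checked over $\bC$
\cite[Lem.~2.12]{Orl02}. The kernel of an equivalence has the following
standard properties \cite[Ch.~4--6]{Huy}:
\begin{itemize}
\item[(K1)] $X$ and $Y$ have the same dimension $n$, $\End(P)=\bR$, and
$$
P\otimes p^*\omega_X\simeq P\otimes q^*\omega_Y .
$$
In particular, $\omega_X$ and $\omega_Y$ have the same order.
\item[(K2)] The inverse functor has kernel $P^\vee\otimes q^*\omega_Y[n]$. Thus,
if $\omega_Y$ is trivial and $P_1,P_2$ are the two pullbacks of $P$ to
$X\times X\times Y$, the direct image of $\cHom(P_1,P_2)$ on $X\times X$ is
$\cO_\Delta[-n]$.
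\item[(K3)] The support $Z$ of $P$ maps onto $X$ and onto $Y$, with geometrically
connected fibers.
\end{itemize}
We also use the following fact, from the proof of \cite[Cor.~5.23]{Huy}:
\begin{itemize}
\item[(K4)] Over $\bC$, an integral functor taking each skyscraper sheaf $\cO_x$
to a skyscraper sheaf $\cO_{h(x)}$ is of the form $h_*(-\otimes L)$, where $h$
is a morphism and $L$ is a line bundle.
\end{itemize}

\subsection{Witt groups}
\label{subsect:witt}

Let $V$ be an affine or projective scheme over $\bR$, and $\rW(V)$ the Witt ring
of vector bundles with nondegenerate symmetric forms. A \emph{symmetric complex
of degree $k$} is a perfect complex $E$ with a symmetric pairing
$E\otimes E\ra\cO_V[k]$ inducing $E\simeq E^\vee[k]$; symmetry refers to the
Koszul sign rule. By Balmer's theorem \cite{Bal}, a symmetric complex of degree
zero has a class $[E]\in\rW(V)$, compatible with sums and pullbacks. If $E$ is a
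bounded complex of vector bundles and the form is given by a symmetric
isomorphism of complexes, then $[E]$ is the class of the degree zero term $E^0$.

If $E$ has degree $k$ divisible by four, then $E[-k/2]$ is symmetric of degree
zero, and we write $[E]$ for its class. In the rest of this section,
\emph{$n$ is a positive multiple of four}. We need two constructions from
\cite{CH}.

\smallskip
\emph{Classes of subschemes.}
Let $i:L\ra V$ be a regular closed immersion of codimension $n$, with a
trivialization of the determinant of its normal bundle. The fundamental local
isomorphism makes $i_*\cO_L$ a symmetric complex of degree $n$. On the Koszul
complex of local equations compatible with the trivialization, the form is the
wedge product followed by projection to the top exterior power. Put
$$
\kappa(L)=[i_*\cO_L]\in\rW(V).
$$
This commutes with any pullback under which the local equations remain a regular
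sequence.

In particular, take $V=\Spec C^\infty(M)$, with $M$ a closed manifold. A closed
submanifold $L\subset M$ of codimension $n$ defines a regular immersion, by
Hadamard's lemma. A coorientation of $L$ fixes the trivialization up to the
square of a unit, and so determines $\kappa(L)$. This class is additive for
disjoint unions, changes sign with the coorientation, and commutes with pullback
by smooth maps transverse to $L$.

\smallskip
\emph{Direct images.}
Let $Y$ be a smooth projective real variety of dimension $n$, with a volume form
defined over $\bR$. For any smooth projective real variety $S$, consider the
projection $\pi:S\times Y\ra S$. By Grothendieck duality, the trace
$\pi_*\cO\ra\cO_S[-n]$ makes the direct image of a symmetric complex of degree
$k$ a symmetric complex of degree $k-n$. The resulting homomorphism
$$
\pi_*:\rW(S\times Y)\ra\rW(S)
$$
is $\rW(S)$-linear. It commutes with base change in $S$, since $\pi$ is flat.

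\subsection{Signatures}
\label{subsect:sign}

A real vector bundle with a nondegenerate symmetric form, on a closed manifold
$M$, splits as $E_+\oplus E_-$ with $E_+$ positive and $E_-$ negative definite.
The assignment
$$
\sg(E)=\ch\big((E_+-E_-)\otimes\bC\big)\in
\rH^{4*}(M,\bQ):=\bigoplus_j\rH^{4j}(M,\bQ)
$$
is a ring homomorphism on $\rW(\Spec C^\infty(M))$.

If $V$ is a smooth projective real variety, then $V(\bR)$ lies in an affine open
subset of $V$. So there is a morphism $\Spec C^\infty(V(\bR))\ra V$, and $\sg$ is
defined on $\rW(V)$. By \cite{Bru,KSW}, the map
$$
\rW(V)\ra\KO(V(\bR)),\qquad E\mapsto E_+-E_-,
$$
has $2$-primary torsion kernel and cokernel. Hence
\begin{equation}\label{eqn:brumfiel}
\sg:\rW(V)\otimes\bQ\stackrel{\sim}{\longrightarrow}\rH^{4*}(V(\bR),\bQ).
\end{equation}
This includes the case $V(\bR)=\emptyset$, where both sides vanish.

\begin{lemm}\label{lemm:cycle}
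There is a constant $c=\pm2^{n/2}$, depending only on $n$, such that for every
cooriented closed submanifold $L\subset M$ of codimension $n$,
$$
\sg(\kappa(L))=c\,[L]+\text{terms of degree}>n,
$$
where $[L]\in\rH^n(M,\bQ)$ is the fundamental class.
\end{lemm}

\begin{proof}
Let $c$ be the integral of $\sg(\kappa(\mathrm{pt}))$ over the oriented sphere
$\bS^n$. By Thom's theorem \cite{Thom}, the rational homology of $M$ is spanned
by smooth maps $h:N\ra M$ from closed connected oriented manifolds, which we may
take transverse to $L$. If $\dim N<n$, then $h^*\kappa(L)=0$. If $\dim N=n$, then
$$
h^*\kappa(L)=\sum_{z\in h^{-1}(L)}\pm\,\kappa(z),
$$
where $z$ is cooriented by the orientation of $N$ and the signs are the local
intersection numbers. Each $\kappa(z)$ is the pullback of $\kappa(\mathrm{pt})$
under a smooth map $N\ra\bS^n$ of degree one, collapsing the complement of a ball
around $z$. This proves the formula.

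To find $c$, take a vector field on $\bS^n$ with two nondegenerate zeros, each
of index one. Its Koszul complex represents the sum of their two classes. The
Witt class of this complex is that of $\Lambda^{n/2}T^*\bS^n$ with the wedge
pairing, up to sign. The positive and negative parts are the eigenbundles of the
Hodge star. By \cite[\S6]{AS}, their difference has Chern character
$$
\pm\prod_{j=1}^{n/2}(e^{x_j}-e^{-x_j})=\pm2^{n/2}e(T\bS^n),
$$
where the $x_j$ are the formal roots of the Euler class. Thus
$2c=\pm2^{n/2}\cdot2$.
\end{proof}

The next lemma is a weak Riemann--Roch theorem for $\pi_*$. We orient $Y(\bR)$
by the volume form.

\begin{lemm}\label{lemm:RR}
There is a linear functional $\lambda$ on $\rH^*(Y(\bR),\bQ)$, zero in degrees
not divisible by four, such that for all $S$ and all $a\in\rW(S\times Y)$,
$$
\sg(\pi_*a)=(\id\otimes\lambda)(\sg(a)).
$$
On $\rH^n(Y(\bR),\bQ)$ we have $\lambda=\pm2^{-n/2}\int_{Y(\bR)}$.
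\end{lemm}

\begin{proof}
By \eqref{eqn:brumfiel}, $\pi_*$ induces maps
$$
\lambda_S:\rH^{4*}(S(\bR)\times Y(\bR),\bQ)\ra\rH^{4*}(S(\bR),\bQ).
$$
They are linear over $\rH^{4*}(S(\bR),\bQ)$ and natural for morphisms of real
varieties $S$. Let $\lambda=\lambda_{\Spec\bR}$, extended by zero to the other
degrees. Take $\xi\in\rH^i(S(\bR))$ and $\eta\in\rH^j(Y(\bR))$ with $4\mid i+j$.
We must show that
$$
\lambda_S(\xi\times\eta)=\lambda(\eta)\,\xi.
$$
If $4\mid j$, this follows from linearity and naturality.

Otherwise, choose $k,l\in\{1,2,3\}$ with $4\mid k+i$ and $4\mid l+j$, so that
$k+l=4$. Let $Q_k$ and $Q_l$ be smooth quadrics with real loci $\bS^k$ and
$\bS^l$, and let $e_k,e_l$ generate the top cohomology of these spheres. We
evaluate $\lambda_{Q_k\times Q_l\times S}$ on the product of $e_k,e_l,\xi,\eta$,
pulling out first $e_ke_l$ and then $e_k\xi$. Omitting pullbacks, this gives
$$
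e_k\,e_l\,\lambda_S(\xi\times\eta)=\pm\,e_k\,\xi\,\lambda_{Q_l}(e_l\times\eta).
$$
The last factor lies in $\rH^{4*}(\bS^l)=\rH^0(\bS^l)$. It vanishes, by naturality
for the inclusion of a real point in $Q_l$. So $\lambda_S(\xi\times\eta)=0$, as
required.

For the last assertion, apply $\pi_*$ to the symmetric complex $\cO_\Delta$ on
$Y\times Y$, where the normal determinant of $\Delta$ is trivialized by the
volume form. We get $\cO_Y$ with a form given by a unit of $\rH^0(Y,\cO_Y)=\bR$.
Restricting to $y\in Y(\bR)$ shows that $\pi_*\kappa(y)\in\rW(\bR)=\bZ$ is a sign
$\varepsilon$ \emph{independent of $y$}. By Lemma~\ref{lemm:cycle},
$\lambda([y])=\varepsilon/c$. The classes $[y]$ span $\rH^n(Y(\bR),\bQ)$.
\end{proof}

\section{Volumes of real loci}
\label{sect:volume}

In this section $X$ and $Y$ have trivial canonical bundles, and $\Phi=\Phi_P$ is
an equivalence. We fix volume forms on $X$ and $Y$ defined over $\bR$, and use
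them to orient the real loci.

\subsection{Construction}
\label{subsect:construct}

Assume for now that $n=\dim X$ is a positive multiple of four. Consider the Weil
restriction
$$
S=\Res_{\bC/\bR}(X_\bC).
$$
Thus $S_\bC=X_\bC\times X_\bC$, with conjugation
$(x,x')\mapsto(\bar x',\bar x)$, and the first projection identifies $S(\bR)$ with
$X(\bC)$. The diagonal descends to a closed immersion
$$
\delta:X\ra S,
$$
which on real points is the inclusion $X(\bR)\subset X(\bC)$. Its normal bundle
is identified with $T_X$, through multiplication by $\sqrt{-1}$. The volume form
therefore defines a class $\kappa(X)\in\rW(S)$. The corresponding coorientation
of $X(\bR)$ in $X(\bC)$ induces our orientation of $X(\bR)$, up to one overall
sign.

Represent $P$ by a bounded complex of vector bundles on $X\times Y$. Let
$P_1,P_2$ be its two pullbacks to $(S\times Y)_\bC=(X\times X\times Y)_\bC$. They
are exchanged by conjugation. Let $\cQ$ be the direct image of $P_1$ under
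$(S\times Y)_\bC\ra S\times Y$, and let $J$ be the endomorphism of $\cQ$ given by
multiplication by $\sqrt{-1}$. Then
$$
\cQ_\bC=P_1\oplus P_2,
$$
and the summands are the eigenspaces of $J$. Define
$$
\cA=\{a\in\cHom(\cQ,\cQ)\mid aJ=-Ja\},
$$
the complex of antilinear endomorphisms. We have
\begin{equation}\label{eqn:AC}
\cA_\bC=\cHom(P_1,P_2)\oplus\cHom(P_2,P_1).
\end{equation}
The supertrace pairing $(a,a')\mapsto\str(aa')$ is symmetric and identifies the
complex $\cA$ with its dual. We obtain a class
$$
[\cA]\in\rW(S\times Y).
$$
Note that $a\mapsto Ja$ is an isometry of $\cA$ with square $-1$, since
$JaJa'=aa'$.

\begin{prop}\label{prop:diagonal}
In $\rW(S)$ we have $\pi_*[\cA]=\pm2\,\kappa(X)$.
\end{prop}

\begin{proof}
Put $\cH=\pi_*\cA[n]$. This is a symmetric complex of degree $n$ representing
$\pi_*[\cA]$. By \eqref{eqn:AC} and (K2), $\cH_\bC\simeq\cO_\Delta^{\oplus2}$.
Hence $U=\Hom(\delta_*\cO_X,\cH)$ is a two-dimensional real vector space, and
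evaluation
$$
U\otimes_\bR\delta_*\cO_X\ra\cH
$$
is an isomorphism, because it is one over $\bC$.

Since $\End(\delta_*\cO_X)=\bR$, the form on $\cH$ is the tensor product of the
form defining $\kappa(X)$ with a nondegenerate symmetric form on $U$. The
isometry $a\mapsto Ja$ induces an isometry $j$ of $U$ with $j^2=-1$. For nonzero
$v\in U$, the vectors $v$ and $jv$ form an orthogonal basis and have the same
square. So $U$ is definite, with class $\pm2$ in $\rW(\bR)$.
\end{proof}

\begin{prop}\label{prop:adams}
On $(S\times Y)(\bR)=X(\bC)\times Y(\bR)$ we have
$$
\sg([\cA])=2\sum_{k\text{ even}}2^k\,\ch_k(P)|_{X(\bC)\times Y(\bR)}.
$$
\end{prop}

\begin{proof}
The class of $\cA$ is that of $\cA^0$. This is the orthogonal sum over $j$ of the
bundles of antilinear endomorphisms of $\cQ^j$, with the forms $(-1)^j\tr(aa')$.
On $X(\bC)\times Y(\bR)$, the bundle $(\cQ^j,J)$ is the restriction $E$ of the
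complex vector bundle $P^j$.

A Hermitian metric on $E$ identifies antilinear endomorphisms with $E\otimes E$.
Transposition with respect to the underlying Euclidean metric becomes the
exchange of factors. The form $\tr(aa')$ is positive definite on symmetric
endomorphisms and negative definite on skew ones. So the difference of its
positive and negative parts is the virtual real bundle underlying
$$
\Sym^2E-\Lambda^2E=\psi^2E,
$$
where $\psi^2$ is the Adams operation. Its complexification is
$\psi^2E+\psi^2\bar E$, with Chern character $\sum_k2^k(1+(-1)^k)\ch_k(E)$. Now
take the alternating sum over $j$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:volume}}

The cohomological transform $\Phi^{\rH}$ is the correspondence given by
$\ch(P)\sqrt{\mathrm{td}(X\times Y)}$. For a class $\gamma$ of Hodge type $(k,k)$
on $X\times Y$, the class $q_*(p^*\Omega_X\cdot\gamma)$ has type $(k,k-n)$. It
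therefore vanishes unless $k=n$, and depends only on the component of $\gamma$ in
$\rH^{0,n}(X)\otimes\rH^{n,0}(Y)$. The positive degree parts of the Todd classes
do not contribute to this component. Thus
\begin{equation}\label{eqn:hodge}
q_*\big(p^*\Omega_X\cdot\ch_k(P)\big)=
\begin{cases}\Omega_Y&k=n,\\ 0&k\neq n.\end{cases}
\end{equation}
Since $\Phi^{\rH}$ is an isomorphism, $\Omega_Y\neq0$.

The exterior product $P^{\boxtimes4}$ gives an equivalence between $X^4$ and
$Y^4$, taking $\Omega_X^{\boxtimes4}$ to $\pm\Omega_Y^{\boxtimes4}$. Both
integrals in the theorem are raised to the fourth power. We may therefore assume
that $4\mid n$.

We compute
$$
I=\int_{X(\bC)}\Omega_X\cdot\sg(\pi_*[\cA]),
$$
which involves only the degree $n$ part of the signature. By
Proposition~\ref{prop:diagonal} and Lemma~\ref{lemm:cycle},
$$
I=\pm2\cdot2^{n/2}\int_{X(\bR)}\Omega_X.
$$
By Lemma~\ref{lemm:RR}, Proposition~\ref{prop:adams}, and \eqref{eqn:hodge},
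$$
I=\lambda\big(2\cdot2^n\,\Omega_Y|_{Y(\bR)}\big)
=\pm2\cdot2^{n/2}\int_{Y(\bR)}\Omega_Y.
$$
Finally, $\Omega_X$ is a constant multiple of the volume form orienting $X(\bR)$,
so that
$$
\Big|\int_{X(\bR)}\Omega_X\Big|=\int_{X(\bR)}|\Omega_X|,
$$
and likewise for $Y$. \qed

\section{Analysis of supports}
\label{sect:support}

We now drop the assumption on the canonical bundle. We reduce
Theorem~\ref{theo:main} to Theorem~\ref{theo:volume} by passing first to
subvarieties and then to \'etale covers.

\subsection{Passing to subvarieties}
\label{subsect:sub}

We use the quotient theorem of Campana \cite{Cam}, in the form given by Koll\'ar
\cite[IV.4.16]{Kol}. Let $X$ be a normal complex projective variety and
$Z\subset X\times Y$ a closed subset, with $Y$ projective. Assume that the fibers
$Z_y\subset X$ are connected and cover $X$. Call two points of $X$
\emph{equivalent} if they are joined by a connected chain of fibers $Z_y$. Then
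there are a dense open subset $X^\circ\subset X$ and a proper surjective morphism
$X^\circ\ra B$, each of whose fibers is an equivalence class in $X$.

The comparison of canonical classes along the support of a kernel, in Step 2
below, is due to Kawamata \cite{Kaw02}. Step 3 uses a truncation argument of
Keller \cite{Kel}; for related results on kernels over a base, see \cite{Tod,LO}.

\begin{prop}\label{prop:sub}
Let $X$ and $Y$ be derived equivalent smooth projective varieties over $\bR$,
with $X(\bR)\neq\emptyset$. There are smooth closed subvarieties $F\subset X$ and
$G\subset Y$, derived equivalent over $\bR$, such that $F(\bR)\neq\emptyset$ and
$\omega_F$ is torsion.
\end{prop}

\begin{proof}
Let $P$ be the kernel and $Z$ its reduced support.

\smallskip
\emph{Step 1: the fibrations.}
By (K3), the quotient theorem applies to $Z_\bC$ and gives $f:X^\circ\ra B$. The
equivalence relation is stable under conjugation. Hence so is the subfield
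$\bC(B)\subset\bC(X)$, which consists of the functions constant on general
classes. After shrinking $B$, we may assume that $X^\circ$, $B$, and $f$ are
defined over $\bR$.

Each fiber $Z_y$ is either contained in a fiber of $f$ or disjoint from
$X^\circ$. Put $Z^\circ=Z\cap p^{-1}(X^\circ)$. Then $Y^\circ=q(Z^\circ)$ is the
complement of $q(Z\setminus Z^\circ)$. So it is open and dense in $Y$, and
$Z^\circ=Z\cap q^{-1}(Y^\circ)$. The image of
$$
(q,f\circ p):Z^\circ\ra Y^\circ\times B
$$
is closed, and its projection to $Y^\circ$ is proper and bijective on complex
points. By Zariski's main theorem, it is the graph of a morphism
$g:Y^\circ\ra B$. This morphism is proper and surjective with geometrically
connected fibers, because $Z^\circ\ra B$ has these properties and $Z^\circ$ maps
onto $Y^\circ$.

Shrink again so that $B=\Spec A$ is smooth and affine, and $f$ and $g$ are
smooth. We have
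$$
Z^\circ\subset X^\circ\times_BY^\circ.
$$
As $X$ is smooth, $X(\bR)$ is Zariski dense. Choose $x\in X^\circ(\bR)$ and put
$$
b=f(x),\qquad F=f^{-1}(b),\qquad G=g^{-1}(b).
$$

\smallskip
\emph{Step 2: $\omega_F$ is torsion.}
Let $C\ra Z_\bC$ be a morphism from a smooth projective curve. The pullback of
$P$ to $C$ has full support, so one of its cohomology sheaves has positive rank.
Pulling back the isomorphism in (K1) and comparing degrees, we find
\begin{equation}\label{eqn:degree}
\deg_C p^*\omega_X=\deg_C q^*\omega_Y.
\end{equation}

Let $Z_k$ be the projective scheme of chains $(x_0,y_1,x_1,\dots,y_k,x_k)$ in
which $(x_{i-1},y_i)$ and $(x_i,y_i)$ lie in $Z$. Since $F(\bC)$ is an
equivalence class, the closed images of the maps $(x_0,x_k):Z_k\ra X\times X$
cover $(F\times F)(\bC)$. As $\bC$ is uncountable, one of these images contains
$F\times F$.

Given a curve $C\subset F_\bC$, some finite cover of $C\times\{x\}$ lifts to this
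$Z_k$. By \eqref{eqn:degree}, $x_0^*\omega_X$ and $x_k^*\omega_X$ have the same
degree on the lift. The second degree is zero, because $x_k$ is constant. So
$\omega_F\simeq\omega_X|_F$ is numerically trivial. A numerically trivial
canonical bundle on a smooth complex projective variety is torsion
\cite[Th.~8.2]{Kaw85}. The same holds over $\bR$, since $\Pic(F)$ injects into
$\Pic(F_\bC)$.

\smallskip
\emph{Step 3: the kernel comes from the fiber product.}
Let $P^\circ$ be the restriction of $P$ to $V=X^\circ\times Y^\circ$. Convolution
with $P$ is an equivalence
$$
D^b(X^\circ\times X)\ra D^b(X^\circ\times Y).
$$
It takes the structure sheaf of the diagonal to the restriction of $P$, whose
support lies in $V$. Therefore
$$
\Ext^{<0}(P^\circ,P^\circ)=0,\qquad \End(P^\circ)\simeq\cO(X^\circ).
$$
In particular, $\End(P^\circ)$ is reduced. For $a\in A$, the function
$f^*a-g^*a$ vanishes on the support of $P^\circ$. It thus acts nilpotently on
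$P^\circ$, hence by zero. So the action of $\Lambda=A\otimes_\bR A$ on $P^\circ$
in the derived category factors through the multiplication map $\Lambda\ra A$.

Represent $P^\circ$ by a bounded below complex $I$ of injective $\cO_V$-modules.
The differential graded $\Lambda$-algebra $E=\tau_{\le0}\Hom^\bullet(I,I)$ maps
quasi-isomorphically onto $\End(P^\circ)$. Since $V$ is flat over $\Lambda$, the
map
$$
\cO_V\otimes_\Lambda E\ra\cO_V\otimes_\Lambda\End(P^\circ)
$$
is a quasi-isomorphism of sheaves of differential graded algebras. Now $I$ is a
module over the source. By derived extension of scalars, it is quasi-isomorphic
to a complex of modules over the target, and so to a complex of modules over
$$
\cO_V\otimes_\Lambda A=\cO_{X^\circ\times_BY^\circ}.
$$
Thus $P^\circ$ is the direct image of some $\cP\in D^b(X^\circ\times_BY^\circ)$.
This complex is perfect, as the fiber product is smooth.

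\smallskip
\emph{Step 4: the equivalence on fibers.}
Let $\Phi_b:D^b(F)\ra D^b(G)$ be the functor with kernel $\cP|_{F\times G}$, and
let $i:F\ra X$ and $j:G\ra Y$ be the inclusions. Flat base change and the
projection formula give
$$
\Phi_P\circ i_*\simeq j_*\circ\Phi_b.
$$
The inverse kernel $P^\vee\otimes q^*\omega_Y[n]$ also has support $Z$, so Step 3
applies to it. We obtain an integral functor $\Psi_b$ with
$\Phi_P^{-1}\circ j_*\simeq i_*\circ\Psi_b$. Hence
$$
i_*\Psi_b\Phi_b\simeq i_*,\qquad j_*\Phi_b\Psi_b\simeq j_*,
$$
and the same holds over $\bC$. So $\Psi_b\Phi_b$ and $\Phi_b\Psi_b$ fix every
skyscraper sheaf. They are equivalences by (K4), and therefore so is $\Phi_b$.
\end{proof}

\subsection{Canonical covers}
\label{subsect:covers}

Over $\bC$, Bridgeland and Maciocia \cite{BM} showed that equivalences lift to
canonical covers. Over $\bR$ these covers have twisted forms, which we need to
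match.

\begin{prop}\label{prop:cover}
Let $X$ and $Y$ be derived equivalent smooth projective varieties over $\bR$,
with $\omega_X$ torsion and $X(\bR)\neq\emptyset$. There are finite \'etale
covers
$$
\alpha:\widetilde X\ra X,\qquad\beta:\widetilde Y\ra Y
$$
over $\bR$ such that $\widetilde X$ and $\widetilde Y$ are varieties with trivial
canonical bundles, derived equivalent over $\bR$, and
$\widetilde X(\bR)\neq\emptyset$.
\end{prop}

\begin{proof}
Let $m$ be the common order of $\omega_X$ and $\omega_Y$, and fix an isomorphism
$$
u:P\otimes p^*\omega_X\ra P\otimes q^*\omega_Y.
$$
Choose a trivialization $s_X$ of $\omega_X^m$ whose value at some real point is
the $m$th power of a real vector. Since $\End(P)=\bR$, there is a unique
trivialization $s_Y$ of $\omega_Y^m$ such that the $m$-fold iterate of $u$ takes
$\id_P\otimes s_X$ to $\id_P\otimes s_Y$. Put
$$
\widetilde X=\{v\in\omega_X\mid v^m=s_X\},\qquad
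\widetilde Y=\{w\in\omega_Y\mid w^m=s_Y\}.
$$
These covers are geometrically connected, since $m$ is the exact order. Their
canonical bundles have tautological trivializations, and $\widetilde X$ has a
real point.

With these trivializations, $u$ becomes an automorphism $\theta$ of
$P'=(\alpha\times\beta)^*P$, with $\theta^m=1$. Let $\widetilde P$ be the summand
of $P'$ cut out by the idempotent $\frac1m\sum_{j=0}^{m-1}\theta^j$. It is defined
over $\bR$, and we check over $\bC$ that it gives an equivalence.

Over $\bC$, the complex $P'$ is the sum of the $m$ eigensummands of $\theta$. A
deck transformation $\zeta\in\mu_m$ of either cover multiplies $\theta$ by
$\zeta^{\pm1}$, so each deck group permutes these summands simply transitively.
It follows that the composite
$$
(\alpha\times\id)^*P\ra(\id\times\beta)_*P'\ra(\id\times\beta)_*\widetilde P
$$
is an isomorphism: its pullback under $\id\times\beta$ is the decomposition of
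$P'$ into eigensummands. Thus
$$
\beta_*\circ\Phi_{\widetilde P}\simeq\Phi_P\circ\alpha_*.
$$
In the same way, the functor $\Psi:D^b(\widetilde Y)\ra D^b(\widetilde X)$ with
kernel $\widetilde P^\vee[n]$ satisfies
$\alpha_*\circ\Psi\simeq\Phi_P^{-1}\circ\beta_*$.

So $\alpha_*\Psi\Phi_{\widetilde P}\simeq\alpha_*$. By (K4),
$\Psi\Phi_{\widetilde P}$ is a twist by a line bundle followed by a deck
transformation, and is an equivalence. The same applies to
$\Phi_{\widetilde P}\Psi$.
\end{proof}

\subsection{Real points}
\label{subsect:real}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
By symmetry, it suffices to show that $X(\bR)\neq\emptyset$ implies
$Y(\bR)\neq\emptyset$. Take $F\subset X$ and $G\subset Y$ as in
Proposition~\ref{prop:sub}. If they have dimension zero, then $G$ is a real
point, being smooth and geometrically connected.

Otherwise, Proposition~\ref{prop:cover} gives derived equivalent covers
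$\widetilde F$ and $\widetilde G$ with trivial canonical bundles, and
$\widetilde F(\bR)\neq\emptyset$. The volume of $\widetilde F(\bR)$ is positive.
By Theorem~\ref{theo:volume}, so is that of $\widetilde G(\bR)$. Any real point of
$\widetilde G$ maps to a real point of $Y$.
\end{proof}

\begin{coro}\label{coro:closed}
Let $X$ and $Y$ be derived equivalent smooth projective varieties over a field
$K$ of characteristic zero.
\begin{enumerate}
\item For every real closed field $R\supset K$, $X(R)\neq\emptyset$ if and only
if $Y(R)\neq\emptyset$.
\item $-1$ is a sum of squares in $K(X)$ if and only if it is one in $K(Y)$.
\item If $K$ is a totally real number field, then $X$ has a point over a totally
real finite extension of $K$ if and only if $Y$ does.
\end{enumerate}
\end{coro}

\begin{proof}
Spread out $X$, $Y$, the kernel, its inverse, and the isomorphisms of their
convolutions with the diagonals. We obtain smooth projective families with
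derived equivalent, geometrically integral fibers, over an affine $\bQ$-scheme
$T$ of finite type. The assertion that, over each point of $T$, either both
fibers have a point or neither does, is a first-order sentence with rational
coefficients. It holds in $\bR$ by Theorem~\ref{theo:main}. By Tarski's theorem
it holds in every real closed field, which proves (1).

By the Artin--Lang theorem, $K(X)$ is formally real exactly when $X$ has a point
over some real closed field containing $K$. This gives (2).

By Moret-Bailly's theorem \cite[Th.~1.3]{MB}, a smooth variety over a totally real
number field has a totally real point exactly when it has a real point at each
archimedean place. This gives (3).
\end{proof}

\subsection{Examples and questions}
\label{subsect:examples}

Theorem~\ref{theo:volume} concerns the total volume of the real locus. The
individual components need not correspond.

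\begin{exam}\label{exam:components}
Consider the genus two curve
$$
C:\ y^2=-(x^2-1)(x^2-4)(x^2+1),
$$
with the involution $\gamma(x,y)=(-x,y)$. Its real locus consists of two circles,
exchanged by $\gamma$. The twist of $C$ by $\gamma$ is
$$
C':\ y^2=(x^2+1)(x^2+4)(x^2-1),
$$
whose real locus is one circle.

For a real curve with $r\ge1$ circles, the components of $\Pic^d(\bR)$ correspond
to the vectors in $(\bZ/2)^r$ with sum $d$ modulo two, by recording the parity of
a divisor on each circle \cite{GH}. Thus $\gamma$ preserves each of the two
components of $\Pic^0_C(\bR)$ and exchanges the two components of
$\Pic^1_C(\bR)$. Each $\Pic^d_{C'}(\bR)$ is connected.

Let $E$ be a real elliptic curve with $E(\bR)$ connected, and let $e$ be its real
point of order two. Set
$$
X_d=(\Pic^d_C\times E)/(\bZ/2),\qquad B=E/\langle e\rangle,
$$
where the generator acts by $\gamma$ and by translation by $e$. The divisor
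$$
\{(L,M)\mid\rH^1(C,L\otimes M)\neq0\}\subset\Pic^0_C\times\Pic^1_C
$$
is $\gamma$-invariant, and its line bundle is the kernel of an equivalence
\cite[Th.~2 and \S2.2]{AAFH}. It gives a line bundle on $X_0\times_BX_1$, which
induces an equivalence on each fiber over $B$. Hence $D^b(X_0)\simeq D^b(X_1)$
over $\bR$.

The locus $B(\bR)$ has two circles. Over the identity component, $X_d(\bR)$ is the
mapping torus of $\gamma$ on $\Pic^d_C(\bR)$. Over the other, it is a bundle with
connected fiber $\Pic^d_{C'}(\bR)$. So $X_0(\bR)$ has three components and
$X_1(\bR)$ has two.
\end{exam}

\begin{rema}
The same curve shows that Theorem~\ref{theo:main} fails over $\bR((t))$, even for
isotrivial families of the kind studied in \cite{HT23}. Twist $\Pic^0_C$ and
$\Pic^1_C$ by $\gamma$ and the extension $\bR((\sqrt t))/\bR((t))$. The two twists
are derived equivalent, by \cite[Th.~2]{AAFH}, and the first has a rational
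point. A rational point of the second would specialize to a real point of
$\Pic^1_C$ fixed by $\gamma$, and there is none.
\end{rema}

Our argument depends on signatures, and it does not address Esnault's question
over $\bC((t))$ or over $p$-adic fields. In the latter case there is a natural
analog of Theorem~\ref{theo:volume}:
\begin{quote}
Do derived equivalent varieties with trivial canonical bundle over a $p$-adic
field have the same volume, for corresponding volume forms?
\end{quote}
For varieties with good reduction, Weil's formula expresses these volumes through
point counts. The question is then closely tied to the derived invariance of zeta
functions, studied in \cite{Hon15,Hon18}.

\begin{thebibliography}{AAFH21}

\bibitem[AAFH21]{AAFH}
N.~Addington, B.~Antieau, S.~Frei, and K.~Honigs.
Rational points and derived equivalence.
{\em Compos. Math.}, 157(5):1036--1050, 2021.

\bibitem[AB18]{AB}
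A.~Auel and M.~Bernardara.
Semiorthogonal decompositions and birational geometry of del Pezzo surfaces over
arbitrary fields.
{\em Proc. Lond. Math. Soc.}, 117(1):1--64, 2018.

\bibitem[ADPZ17]{ADPZ}
K.~Ascher, K.~Dasaratha, A.~Perry, and R.~Zhou.
Rational points on twisted K3 surfaces and derived equivalences.
In {\em Brauer groups and obstruction problems}, Progr. Math. 320, pages 13--28.
Birkh\"auser, 2017.

\bibitem[AKW17]{AKW}
B.~Antieau, D.~Krashen, and M.~Ward.
Derived categories of torsors for abelian schemes.
{\em Adv. Math.}, 306:1--23, 2017.

\bibitem[AS68]{AS}
M.~F. Atiyah and I.~M. Singer.
The index of elliptic operators. III.
{\em Ann. of Math. (2)}, 87:546--604, 1968.

\bibitem[Bal01]{Bal}
P.~Balmer.
Triangular Witt groups. II. From usual to derived.
{\em Math. Z.}, 236(2):351--382, 2001.

\bibitem[BH04]{BH}
I.~Brunner and K.~Hori.
Orientifolds and mirror symmetry.
{\em J. High Energy Phys.}, 2004(11):005, 2004.

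\bibitem[BM17]{BM}
T.~Bridgeland and A.~Maciocia.
Fourier--Mukai transforms for quotient varieties.
{\em J. Geom. Phys.}, 122:119--127, 2017.

\bibitem[Bru84]{Bru}
G.~W. Brumfiel.
Witt rings and $K$-theory.
{\em Rocky Mountain J. Math.}, 14(4):733--765, 1984.

\bibitem[Bry00]{Bry}
R.~L. Bryant.
Calibrated embeddings in the special Lagrangian and coassociative cases.
{\em Ann. Global Anal. Geom.}, 18:405--435, 2000.

\bibitem[Cam81]{Cam}
F.~Campana.
Cor\'eduction alg\'ebrique d'un espace analytique faiblement k\"ahl\'erien compact.
{\em Invent. Math.}, 63(2):187--223, 1981.

\bibitem[CH11]{CH}
B.~Calm\`es and J.~Hornbostel.
Push-forwards for Witt groups of schemes.
{\em Comment. Math. Helv.}, 86(2):437--468, 2011.

\bibitem[GH81]{GH}
B.~H. Gross and J.~Harris.
Real algebraic curves.
{\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 14(2):157--182, 1981.

\bibitem[Hon15]{Hon15}
K.~Honigs.
Derived equivalent surfaces and abelian varieties, and their zeta functions.
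{\em Proc. Amer. Math. Soc.}, 143(10):4161--4166, 2015.

\bibitem[Hon18]{Hon18}
K.~Honigs.
Derived equivalence, Albanese varieties, and the zeta functions of 3-dimensional
varieties. With an appendix by J.~Achter, S.~Casalaina-Martin, K.~Honigs, and
C.~Vial.
{\em Proc. Amer. Math. Soc.}, 146(3):1005--1013, 2018.

\bibitem[HT17]{HT17}
B.~Hassett and Yu.~Tschinkel.
Rational points on K3 surfaces and derived equivalence.
In {\em Brauer groups and obstruction problems}, Progr. Math. 320, pages 87--113.
Birkh\"auser, 2017.

\bibitem[HT22]{HT23}
B.~Hassett and Yu.~Tschinkel.
Equivariant derived equivalence and rational points on K3 surfaces, 2022.
{\tt arXiv:2205.14470}.

\bibitem[Huy06]{Huy}
D.~Huybrechts.
{\em Fourier--Mukai transforms in algebraic geometry}.
Oxford University Press, 2006.

\bibitem[Kaw85]{Kaw85}
Y.~Kawamata.
Minimal models and the Kodaira dimension of algebraic fiber spaces.
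{\em J. Reine Angew. Math.}, 363:1--46, 1985.

\bibitem[Kaw02]{Kaw02}
Y.~Kawamata.
$D$-equivalence and $K$-equivalence.
{\em J. Differential Geom.}, 61(1):147--171, 2002.

\bibitem[Kel00]{Kel}
B.~Keller.
Bimodule complexes via strong homotopy actions.
{\em Algebr. Represent. Theory}, 3(4):357--376, 2000.

\bibitem[Kol96]{Kol}
J.~Koll\'ar.
{\em Rational curves on algebraic varieties}.
Springer, 1996.

\bibitem[KSW16]{KSW}
M.~Karoubi, M.~Schlichting, and C.~Weibel.
The Witt group of real algebraic varieties.
{\em J. Topol.}, 9(4):1257--1302, 2016.

\bibitem[LO22]{LO}
M.~Lieblich and M.~Olsson.
Derived equivalences over base schemes and support of complexes.
Preprint, 2022.

\bibitem[MB89]{MB}
L.~Moret-Bailly.
Groupes de Picard et probl\`emes de Skolem. II.
{\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 22(2):181--194, 1989.

\bibitem[Orl97]{Orl97}
D.~O. Orlov.
Equivalences of derived categories and K3 surfaces.
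{\em J. Math. Sci. (New York)}, 84(5):1361--1381, 1997.

\bibitem[Orl02]{Orl02}
D.~O. Orlov.
Derived categories of coherent sheaves on abelian varieties and equivalences
between them.
{\em Izv. Math.}, 66(3):569--594, 2002.

\bibitem[Tho54]{Thom}
R.~Thom.
Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables.
{\em Comment. Math. Helv.}, 28:17--86, 1954.

\bibitem[Tod06]{Tod}
Y.~Toda.
Fourier--Mukai transforms and canonical divisors.
{\em Compos. Math.}, 142(4):962--982, 2006.

\end{thebibliography}

\end{document}
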